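# The Berry–Tabor conjecture for almost every smooth central potential and almost every smooth sphere of revolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the scattering phases of almost every smooth, compactly supported central potential converge, on the scale of their mean spacing, to a Poisson point process. In particular their gaps are exponentially distributed. The convergence holds along all energies $k^2\to\infty$, uniformly for coupling constants from $k^{1+\gamma}$ up to the semiclassical size $k^2$, and trapping is allowed. We prove the same for the desymmetrised Laplace spectrum of almost every smooth rotationally symmetric metric on the two-sphere.

## 1. Introduction

### 1.1. The problem and previous results

The scattering matrix of $-\Delta+gV$ at energy $k^2$ is a unitary operator on $L^2(\mathbb S^{d-1})$. The arguments of its eigenvalues are the scattering phases. Bulger and Pushnitski [BP] found their limiting density for fixed $g$ as $k\to\infty$. In the semiclassical regime $g=k^2$, the phases equidistribute under dynamical hypotheses [DGHH, GHZ, I].

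These results concern the macroscopic density. The deeper question is how the phases behave on the scale of their mean spacing. Berry and Tabor [BT] conjectured in 1977 that the levels of a generic integrable quantum system, after removal of symmetries, have the local statistics of a Poisson process, with gap density $e^{-s}$. Smilansky proposed the same for scattering phases (see [ZZ]). The best previous results are of three kinds.

* **Scattering phases.** Zelditch and Zworski [ZZ] proved Poissonian *pair correlation*, along sufficiently sparse sequences of energies, for almost every member of certain two-parameter families of surfaces of revolution with a conic singularity and a cylindrical end.
* **Eigenvalues.** Poissonian pair correlation is known for several spectra given by quadratic forms. See Sarnak [Sa], Eskin–Margulis–Mozes [EMM], Marklof [M2], and recently Kim–Marklof–Welsh [KMW] and Lutsko [L]. VanderKam [V] obtained the $n$-point correlation for almost all flat tori of dimension at least $2n$. None of these results determines the gap distribution. According to [KMW], there is no complete proof of the conjectured behaviour for a single example.
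* **Lattice point models.** Sinai [Si] and Major [Ma] (see also [Mi]) proved Poisson limits for lattice points in a thin strip along a random curve. Their curves are not twice differentiable, so the theorems do not apply to smooth Hamiltonians. See the survey [M1].

We prove the full Poisson limit for two classical families of smooth integrable systems. To our knowledge, this is the first proof of the exponential gap law for the phases of a smooth potential, or for the Laplace spectrum of a smooth compact surface.

### 1.2. Results

For a locally finite multiset $X\subset\mathbb R$ and a measurable $f:\mathbb R\to[0,1]$ of bounded support, put
$$Z_k(X,f)=\int_0^1\prod_{x\in X}\bigl(1-f(k(x-t))\bigr)\,dt .$$

**Definition.** A family $X_k$ is *asymptotically Poisson with density $\rho>0$* if, as $k\to\infty$,
$$\frac{\#(X_k\cap[0,1))}{k}\to\rho,\qquad Z_k(X_k,f)\to\exp\Bigl(-\rho\int f\Bigr)\quad\text{for all such } f .$$

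The second condition says that $k(X_k-t)$, with $t$ uniform in $[0,1]$, converges in distribution to the Poisson process of intensity $\rho$. Thus the numbers of points in disjoint intervals become independent Poisson variables. By Lemma 1 below, the normalised gaps then have limiting density $e^{-s}$.

We now specify "almost every". Fix a nonzero $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$. Let $\xi_{j,i}$ be independent and uniform on $[0,1]$, and set
$$W(s)=\sum_{j\ge2}2^{-j}\sum_{|i|\le j^2\log j}\xi_{j,i}\,\chi\bigl(j^4(s-ij^{-2})\bigr).\tag{1}$$
Let $W_-$ be the same series restricted to $i<0$.

The $j$-th term is supported in $|s|\le\log j+1$. Each of its derivatives is bounded by $2^{-j}$ times a power of $j$. This remains true after multiplication by any fixed power of $e^{|s|}$. Hence the perturbations below are $C^\infty$, including at the origin and at the poles, and range over a compact subset of $C^\infty$. They can be made arbitrarily small by scaling $\chi$.

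**Theorem A (scattering phases).** *Let $d\ge2$, and let $V_0\in C^\infty(\mathbb R^d)$ be any real radial function supported in $|x|\le1$. Put*
$$V(x)=V_0(x)+|x|^{-2}W_-(\log|x|).$$
*Let $e^{i\theta_l(k,g)}$ be the eigenvalue of the scattering matrix of $-\Delta+gV$ at energy $k^2$ on spherical harmonics of degree $l$. Almost surely the following holds. For every $\gamma\in(0,1)$, the multisets*
$$\bigl\{\theta_l(k,g)/2\pi+n:\ 0\le l<k,\ n\in\mathbb Z\bigr\}$$
*are asymptotically Poisson with density $1$ as $k\to\infty$ through the reals, uniformly in*
$$k^{1+\gamma}\le|g|\le k^2/\gamma .$$

Each $l$ is counted once, which removes the rotational degeneracy. The range $l<k$ corresponds to the trajectories that enter the unit ball. The theorem covers $-\hbar^2\Delta+V$ as $\hbar\to0$ at all positive energies simultaneously. The exponent $1$ in the lower bound on $|g|$ cannot be lowered. For $g=o(k)$, which includes the regime of [BP], the Born series shows that all phases are $O(|g|/k)$.

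Next, a smooth rotationally symmetric metric on $\mathbb S^2$ has the form $w(s)(ds^2+d\varphi^2)$ in Mercator coordinates. Here $w(s)\cosh^2s$ is a positive smooth function of $\tanh s\in[-1,1]$. The eigenfunctions are $u(s)e^{\pm i\nu\varphi}$ with $\nu=0,1,2,\dots$. The *desymmetrised spectrum* $\lambda_0\le\lambda_1\le\cdots$ counts each pair $\pm\nu$ once.

**Theorem B (Laplace eigenvalues).** *Let $w_0$ define any smooth rotationally symmetric metric on $\mathbb S^2$, and put $w=w_0+W$. Almost surely, the multisets $\{\sqrt{\lambda_n}-k\}_{n\ge0}$ of the metric defined by $w$ are asymptotically Poisson with density $\mathrm{Area}/4\pi$ as $k\to\infty$ through the reals. In particular, for every $s>0$,*
$$\lim_{N\to\infty}\frac1N\#\Bigl\{n\le N:\ \frac{\mathrm{Area}}{8\pi}(\lambda_{n+1}-\lambda_n)>s\Bigr\}=e^{-s}.\tag{2}$$

Thus the Poisson law already holds within each unit frequency window $[k,k+1]$.

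Both theorems concern one fixed operator; no average over $\xi$ is taken. The law of the perturbation does not depend on $V_0$ or $w_0$. This is the standard meaning of "almost every" in a function space, known as prevalence [HSY]. Some exceptions are unavoidable, as $V=0$ and the round sphere show.

We do not exhibit an explicit example, and we do not treat analytic or finite-dimensional families such as flat tori. We prove convergence in distribution and make no claim about unbounded statistics such as correlation functions.

### 1.3. Idea of the proof

We do not compute higher moments. At frequency $k$ we use only one scale $j\asymp\log k$ of the series (1). We divide the levels into about $\log^2k$ blocks according to the position of their inner turning point.

A bump just beyond the turning points of a block randomises that block. It has negligible effect on the blocks with larger turning points, because their trajectories never reach it. This is the familiar triangular structure of the Abel transform, and it lets us reveal the blocks one at a time. One- and two-point estimates *within* a block then suffice for a Poisson limit. Azuma's inequality makes the failure probability $\exp(-c\log^2k)$, which is small enough to treat all $k$ and $g$ at once.

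The principle that superpositions of many sparse processes are Poisson is classical (Palm, Khinchin, Grigelionis). So are martingale criteria for Poisson convergence [B]. We prove the quantitative version that we need.

## 2. A criterion for Poisson statistics

Suppose that $X$ has $O(k)$ points in $[-1,2]$. For large $k$ only these points affect $Z_k(X,f)$. The inequality $|\prod(1-a_n)-\prod(1-b_n)|\le\sum|a_n-b_n|$, valid for $a_n,b_n\in[0,1]$, gives three stability properties.

* **(S1)** Adding or deleting $\varepsilon k$ points changes $Z_k(X,f)$ by at most $\varepsilon\int f$.
* **(S2)** If $f$ is continuous, moving every point by $o(1/k)$, or replacing $k$ by $k+o(1)$, changes $Z_k(X,f)$ by $o(1)$.
* **(S3)** $|Z_k(X,f)-Z_k(X,\tilde f)|\le C\|f-\tilde f\|_{L^1}$.

By (S3), it suffices to verify the definition for a suitable countable family of continuous $f$.

**Lemma 1.** *Let $X_k$ be asymptotically Poisson with density $\rho$, and let $x_1\le\dots\le x_N$ be its points in $[0,1)$. For every $s>0$, the proportion of $n<N$ with $\rho k(x_{n+1}-x_n)>s$ tends to $e^{-s}$.*

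*Proof.* Take $f=1_{(0,\sigma]}$. Then $Z_k$ is the measure of those $t\in[0,1]$ for which $(t,t+\sigma/k]$ contains no point, and it tends to $e^{-\rho\sigma}$. Since $\sigma$ is arbitrary, $x_1\to0$ and $x_N\to1$. Therefore
$$\frac1k\sum_{n<N}\bigl(k(x_{n+1}-x_n)-\sigma\bigr)_+\to e^{-\rho\sigma}.$$
The left side is convex in $\sigma$ and the limit is differentiable. So the right derivatives converge for $\sigma>0$. As $N\sim\rho k$, this is the claim. ∎

We use Azuma's inequality: a sum of $K$ martingale differences, each bounded by $b$, exceeds $\lambda$ in absolute value with probability at most $2\exp(-\lambda^2/(2Kb^2))$.

**Lemma 2.** *Let $\mathcal F_0\subset\dots\subset\mathcal F_K$ be a filtration and let $B_1,\dots,B_K$ be disjoint finite sets. For $\alpha\in B_i$, let $Y_\alpha:[0,1]\to[0,1]$ be an $\mathcal F_i$-measurable random function, and let $p_\alpha\ge0$ be a constant. Suppose that for every $i$, almost surely,*
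$$\sum_{\alpha\in B_i}\int_0^1Y_\alpha\le\frac CK,\qquad \sum_{\alpha\in B_i}p_\alpha\le\frac CK,$$
$$\sum_{\alpha\in B_i}\int_0^1\bigl|\mathbb E[Y_\alpha(t)\mid\mathcal F_{i-1}]-p_\alpha\bigr|\,dt\le\frac\varepsilon K,\qquad 
\sum_{\substack{\alpha,\beta\in B_i\\ \alpha\ne\beta}}\mathbb E\Bigl[\int_0^1Y_\alpha Y_\beta\Bigm|\mathcal F_{i-1}\Bigr]\le\frac\varepsilon K .$$
*Then for $\lambda>0$,*
$$\mathbb P\Bigl(\Bigl|\int_0^1\prod_\alpha(1-Y_\alpha)-e^{-\sum_\alpha p_\alpha}\Bigr|>2\varepsilon+\frac{C^2}{K}+\lambda\Bigr)\le2e^{-\lambda^2K/(2C^2)}.$$

*Proof.* Let $z_i=\int_0^1\prod_{\alpha\in B_1\cup\dots\cup B_i}(1-Y_\alpha)$, with $z_0=1$, and let $P_i=\sum_{\alpha\in B_i}p_\alpha$. Then $0\le z_{i-1}-z_i\le C/K$. Hence $m_i=z_i-\mathbb E[z_i\mid\mathcal F_{i-1}]$ satisfies $|m_i|\le C/K$.

Bonferroni's inequality gives, with all indices in $B_i$,
$$0\le\prod_\alpha(1-Y_\alpha)-1+\sum_\alpha Y_\alpha\le\sum_{\alpha\ne\beta}Y_\alpha Y_\beta .$$
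Multiply by the product over the earlier blocks, which is $\mathcal F_{i-1}$-measurable and lies in $[0,1]$. Integrating and taking conditional expectations gives
$$\bigl|\mathbb E[z_i\mid\mathcal F_{i-1}]-e^{-P_i}z_{i-1}\bigr|\le 2\varepsilon/K+P_i^2/2 .$$
By telescoping, $z_K-e^{-\sum P_i}$ differs from $\sum_ie^{-(P_{i+1}+\dots+P_K)}m_i$ by at most $2\varepsilon+C^2/K$. Apply Azuma's inequality to the last sum. ∎

## 3. A uniform WKB formula

We need the levels with an error smaller than their mean spacing. The following expansion is classical [O, Ch. 11]. We include a proof by Langer's transformation because uniformity in the potential matters.

Consider functions $q(s)=(s-y)p(s)$ on intervals $[s_0,s_1]$. Assume that $y-s_0$, $s_1-y$ and $p$ are bounded above and below by fixed positive constants, and that each derivative of $p$ has a fixed bound. For a nonzero real solution of $u''+k^2qu=0$, define its *angle* $\Theta$ at $s_1$ by
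$$\cot\Theta=\frac{(q^{1/4}u)'}{kq^{3/4}u}(s_1),\qquad\lfloor\Theta/\pi\rfloor=\#\{\text{zeros of }u\text{ in }(s_0,s_1]\},\tag{3}$$
with $\Theta\in\pi\mathbb Z$ if $u(s_1)=0$.

**Lemma 3.** *If $u(s_0)u'(s_0)\ge0$, then, uniformly in $u$ and $q$,*
$$\Theta=k\int_y^{s_1}\sqrt q\,ds+\frac\pi4+\frac{R(q)}k+O(k^{-2}).$$
*Here $R(q)$ is bounded and independent of $u$ and $k$. On a given interval, $|R(q)-R(\tilde q)|\le C\|q-\tilde q\|_{C^m}$ for a fixed $m$.*

*Proof.* Define
$$\zeta(s)=(s-y)\Bigl(\frac32\int_0^1\sqrt{t\,p(y+t(s-y))}\,dt\Bigr)^{2/3},\qquad H_q=-(\zeta')^{1/2}\bigl((\zeta')^{-1/2}\bigr)''.$$
Then $\zeta(\zeta')^2=q$ and $\zeta'\ge c>0$. Both $\zeta$ and $H_q$ have bounded derivatives and depend smoothly on $q$, with a loss of finitely many derivatives. Direct differentiation shows that
$$U_A=(\zeta')^{-1/2}\mathrm{Ai}(-k^{2/3}\zeta),\qquad U_B=(\zeta')^{-1/2}\mathrm{Bi}(-k^{2/3}\zeta)$$
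solve $U''+(k^2q+H_q)U=0$ exactly.

Apply this construction to $q_\pm=q-k^{-2}H_q\pm k^{-3}$. We have
$$k^2q_\pm+H_{q_\pm}=k^2q\pm k^{-1}+O(k^{-2}).$$
Let $U_\pm$ solve the corresponding equations with the same Cauchy data as $u$ at $s_0$. By Sturm comparison, $\Theta$ lies between their angles, both defined by (3) with the original $q$. So it suffices to compute the angle of $U=U_\pm$. Let $\zeta_\pm,U_A,U_B$ now belong to $q_\pm$.

Write $\mathrm{Ai}(-x)=M(x)\sin\vartheta(x)$ and $\mathrm{Bi}(-x)=M(x)\cos\vartheta(x)$, where $M>0$ and $\vartheta$ increases from $\vartheta(-\infty)=0$. The standard expansions as $x\to+\infty$, which may be differentiated, are
$$M^2=\pi^{-1}x^{-1/2}\bigl(1+O(x^{-3})\bigr),\qquad\vartheta=\tfrac23x^{3/2}+\tfrac\pi4-\tfrac5{48}x^{-3/2}+O(x^{-9/2}).$$

We may assume $U(s_0),U'(s_0)\ge0$. At $s_0$, for large $k$, we have $U_A,U_A',U_B>0>U_B'$. Hence $U$ is a positive multiple of $U_A+(\tan\psi)U_B$, where $|\psi|<\pi/2$ and
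$$-\frac{U_A}{U_B}(s_0)\le\tan\psi\le-\frac{U_A'}{U_B'}(s_0).$$
Both bounds are $O(e^{-ck})$. Thus $U$ is a multiple of $(\zeta_\pm')^{-1/2}M(k^{2/3}\zeta_\pm)\sin\Psi$, where $\Psi=\vartheta(k^{2/3}\zeta_\pm)+\psi$ is increasing and $0\le\Psi(s_0)<\pi$. So $U$ has $\lfloor\Psi(s_1)/\pi\rfloor$ zeros in $(s_0,s_1]$.

At $s_1$, the amplitude $q^{1/4}(\zeta_\pm')^{-1/2}M$ has logarithmic derivative $O(k^{-2})$, and $\Psi'=k\sqrt q\,(1+O(k^{-2}))$. Therefore the angle of $U$ is $\Psi(s_1)+O(k^{-2})$. Taylor's formula gives
$$\tfrac23\zeta_\pm(s_1)^{3/2}=\int_{q_\pm>0}\sqrt{q_\pm}=\int_y^{s_1}\sqrt q-\frac1{2k^2}\int_y^{s_1}\frac{H_q}{\sqrt q}+O(k^{-3}).$$
This proves the expansion, with
$$R(q)=-\frac12\int_y^{s_1}\frac{H_q}{\sqrt q}\,ds-\frac5{48}\zeta(s_1)^{-3/2}.$$
The substitution $s=y+t(s_1-y)$ shows that $R$ is bounded and Lipschitz. ∎

## 4. Model levels and their statistics

### 4.1. A common equation

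Both problems separate to
$$u''+(k^2w(s)-\nu^2)u=0,\qquad s\in\mathbb R.\tag{4}$$

* **Case A (scattering).** Write a radial wave as $r^{-(d-2)/2}u(\log r)$. Then $\nu=l+(d-2)/2$ and $w=e^{2s}(1+\tau V_0(e^s))+\tau W_-(s)$, where $\tau=-g/k^2$.
* **Case B (the sphere).** Here $\nu=0,1,\dots$ and $w=w_0+W$. Put $\tau=1$ and $\gamma=1/2$.

In both cases $k^{\gamma-1}\le|\tau|\le1/\gamma$. Each derivative of $w$ is uniformly $O(e^{-2|s|})$, on $\mathbb R$ in case B and on $s\le1$ in case A. In case A, $w=e^{2s}$ for $s\ge0$.

Fix a small $\kappa>0$ and a number $L\ge3$. From now on, constants and $o(1)$ terms may depend on $\kappa,L,\gamma$, the fixed data and the test functions. They are uniform in $\tau$, $\nu$ and all the $\xi_{j,i}$.

For given large $k$, set
$$j=\lfloor\tfrac\gamma2\log_2k\rfloor,\qquad a=2^{-j},\qquad\delta=j^{-2}.$$
Then
$$a\asymp k^{-\gamma/2},\qquad k|\tau|a\ge k^{\gamma/2},\qquad\delta\asymp(\log k)^{-2}.\tag{5}$$

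**Throughout this section we condition on all coefficients in (1) except those of scale $j$.** Write
$$w=\bar w+\tau a\sum_i\xi_i\chi_i,\qquad\xi_i=\xi_{j,i},\qquad\chi_i(s)=\chi\bigl((s-i\delta)/\delta^2\bigr).$$
The function $\bar w$ is now deterministic. We have $|w-\bar w|\le Ca$, and $w-\bar w=o(1)$ in every $C^m$ norm.

### 4.2. Channels and blocks

Put $\eta=\nu/k$. Call $\nu$ *good* if the following two conditions hold.

* **(G1)** $|\bar w-\eta^2|+|\bar w'|\ge\kappa$ on $\mathbb R$. In case A, also $\eta\le1-\kappa$.
* **(G2)** Every zero of $\bar w-\eta^2$ has distance at least $2\delta^2$ from $\delta\mathbb Z$.

Assume (G1). Letting $s\to-\infty$ gives $\eta^2\ge\kappa$. So the zeros of $\bar w-\eta^2$ lie in a fixed compact interval, which in case A is contained in $(-\infty,0)$. They are simple and at least $c$ apart. Moreover,
$$|\bar w(s)-\eta^2|\ge c\min\{1,\ \text{distance from }s\text{ to the zeros}\}.\tag{6}$$
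Indeed, where the left side is below $\kappa/2$ we have $|\bar w'|\ge\kappa/2$, and moving in the direction in which it decreases leads to a zero.

If (G2) fails, then $|\eta^2-\bar w(i\delta)|\le C\delta^2$ for one of $O(1/\delta)$ indices $i$. Hence
$$\text{only }O(\delta k)\text{ values of }\nu\text{ satisfy (G1) but not (G2).}\tag{7}$$

A *channel* $\alpha$ is a good value $\nu=\nu_\alpha$ together with a component $(y,z)$ of $\{\bar w>\eta^2\}$. It is *closed* if $z<\infty$ and *open* otherwise. Each good $\nu$ has $O(1)$ channels. In case A exactly one of them is open. In case B all are closed.

The *block* $B_i$ consists of the channels with $(i-1)\delta<y<i\delta$. The nonempty blocks lie among $K\asymp1/\delta$ consecutive indices, and for large $k$ all the corresponding bumps $\chi_i$ occur in the series.

If $B_i$ is nonempty, then $\bar w'\ge\kappa/2$ on a neighbourhood of $i\delta$ of fixed size. So distinct channels of $B_i$ have distinct $\nu$, their values of $\eta$ differ by $O(\delta)$, and
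$$\#B_i\le C\delta k.\tag{8}$$

For a channel $\alpha$ and $\tilde\eta=\eta+O(\delta)$, define the action
$$A(\tilde\eta)=\int\sqrt{w-\tilde\eta^2}\,ds .$$
The integral is over the component of $\{w>\tilde\eta^2\}$ close to $(y,z)$, cut off at $s=1$ for an open channel. All channels of one block have the same function $A$. Rescaling the interval of integration to $[0,1]$ shows that $A$ and its first two derivatives are bounded, and are Lipschitz in $w$ for some $C^m$ norm.

### 4.3. Model levels

Fix a small constant $c_0>0$ such that the intervals $[y-c_0,z+c_0]$ belonging to any one good $\nu$ are disjoint.

Let $\alpha$ be closed, and replace $k$ in (4) by $\mu$, where $|\mu-k|\le L+1$. Take nonzero real solutions $u_-,u_+$ with $u_-u_-'\ge0$ at $y-c_0$ and $u_+u_+'\le0$ at $z+c_0$. By (6), Lemma 3 applies on each side of the midpoint $(y+z)/2$, after reflection on the right side. The two angles at the midpoint satisfy
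$$\Theta_-+\Theta_+=\Phi_\alpha(\mu)+o(1/k),\qquad\Phi_\alpha(\mu):=\mu A(\nu/\mu)+\frac\pi2+\frac{R_\alpha}k.\tag{9}$$
Here $R_\alpha$ is the sum of the two values of $R$, *evaluated at $\bar w-\eta^2$*. By the Lipschitz bound in Lemma 3, this replacement costs only $o(1/k)$. In particular $R_\alpha$ is deterministic. If $u_-$ and $u_+$ are proportional, then $\Theta_-+\Theta_+\in\pi\mathbb Z$.

Let $\alpha$ be open. Let $\Theta$ be the angle at $s=1$ of a solution of (4) with $uu'\ge0$ at $y-c_0$. Let $\Theta^0$ and $A^0$ be the corresponding angle and action for the free problem $w=e^{2s}$ and its solution $J_\nu(ke^s)$. In the same way,
$$\Theta-\Theta^0=\Phi_\alpha(k)+o(1/k),\qquad\Phi_\alpha(k):=kA(\eta)-kA^0(\eta)+\frac{R_\alpha}k,\tag{10}$$
with $R_\alpha$ deterministic.

For $|x|\le L+1$ put
$$F_\alpha(x)=\begin{cases}x-\Phi_\alpha(k)/\pi&\text{in case A},\\ \Phi_\alpha(k+x)/\pi&\text{in case B},\end{cases}$$
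and define the *model levels*
$$X_\alpha=\{x\in[-L,L]:F_\alpha(x)\in\mathbb Z\}.$$
Put $\omega_\alpha=1$ in case A, and $\omega_\alpha=\pi^{-1}\int_y^z\bar w\,(\bar w-\eta^2)^{-1/2}ds$ in case B. These numbers are deterministic, and $c\le\omega_\alpha\le C$.

### 4.4. Varying one coefficient

**Lemma 4.** *Let $\alpha\in B_i$. Then $F_\alpha$ does not depend on $\xi_{i'}$ for $i'<i$. Fix the $\xi_{i'}$ with $i'>i$, write $\xi=\xi_i$, and put $v_\alpha=\partial_\xi F_\alpha/\partial_xF_\alpha$. Uniformly for $|x|\le L+1$ and $0\le\xi\le1$:*

1. *$\partial_xF_\alpha=(1+o(1))\,\omega_\alpha$.*
2. *$v_\alpha=(1+o(1))D_\alpha$, where $D_\alpha$ is independent of $(x,\xi)$ and $|D_\alpha|\to\infty$.*
3. *If $\beta\in B_i$ and $\nu_\beta>\nu_\alpha$, then $v_\beta-v_\alpha=(1+o(1))D_{\alpha\beta}$, where $D_{\alpha\beta}$ is independent of $(x,\xi)$ and*
$$|D_{\alpha\beta}|\ge c\,|D_\alpha|\,\frac{\nu_\beta-\nu_\alpha}{\delta k}.$$

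*Proof.* Let $\tilde\eta$ be within $O(1/k)$ of the interval spanned by the values of $\eta$ in the block. Recall that $\bar w'\ge\kappa/2$ near $i\delta$, and that $a+1/k=o(\delta^2)$. By (G2), $w-\tilde\eta^2<0$ at $(i-1)\delta+\delta^2$, while
$$c\delta^2\le w-\tilde\eta^2\le C\delta\quad\text{on }\operatorname{supp}\chi_i.\tag{11}$$
So the interval defining $A$ contains $\operatorname{supp}\chi_i$ and misses $\operatorname{supp}\chi_{i'}$ for $i'<i$. This proves the first assertion. It also gives
$$\partial_\xi A=\tau a\,b,\qquad b(\tilde\eta)=\frac12\int\frac{\chi_i\,ds}{(w-\tilde\eta^2)^{1/2}},\qquad b'(\tilde\eta)=\frac{\tilde\eta}2\int\frac{\chi_i\,ds}{(w-\tilde\eta^2)^{3/2}}.$$
By (11) and $\chi\ge0$,
$$b\ge c\delta^2,\qquad b'\ge c\,b/\delta.\tag{12}$$
Changing $\xi$, or changing $\tilde\eta$ by $O(1/k)$, multiplies $b$ and $b'$ by $1+o(1)$.

In case B put $\mu=k+x$ and
$$T=A-\tilde\eta A'=\int w\,(w-\tilde\eta^2)^{-1/2}ds .$$
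Then $\partial_xF_\alpha=T(\nu_\alpha/\mu)/\pi$, which gives (1). In case A, (1) is trivial, and we put $\mu=k$ and $T=-\pi$. In both cases $|T|\asymp1$, $T'=O(1)$, $T$ is constant up to a factor $1+o(1)$, and
$$v_\alpha=\tau a\mu\,(b/T)(\nu_\alpha/\mu).$$
This gives (2), with $|D_\alpha|\ge ck^{\gamma/2}\delta^2$ by (5) and (12).

Finally, (12) gives $(b/T)'=(1+O(\delta))\,b'/T$, and
$$v_\beta-v_\alpha=\tau a\int_{\nu_\alpha}^{\nu_\beta}(b/T)'(n/\mu)\,dn .$$
The integrand has constant sign, and changes by a factor $1+o(1)$ as $(x,\xi)$ varies. Since $b$ is increasing, its absolute value is at least $c\,b(\nu_\alpha/\mu)/\delta$. This proves (3). ∎

Let $\mathbb E_i$ denote integration over $\xi_i$ alone.

**Lemma 5.** *Let $\alpha\in B_i$. For every bounded measurable $h\ge0$,*
$$\mathbb E_i\sum_{x\in X_\alpha}h(x)=(1+o(1))\,\omega_\alpha\int_{-L}^Lh,\tag{13}$$
*where the $o(1)$ is uniform in $h$. If $\beta\in B_i$ and $\nu_\beta>\nu_\alpha$, then for fixed $C_0$,*
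$$\mathbb E_i\,\#\{x\in X_\alpha:\operatorname{dist}(x,X_\beta)\le C_0/k\}\le C\Bigl(\frac1k+\frac\delta{\nu_\beta-\nu_\alpha}\Bigr).\tag{14}$$

*Proof.* By Lemma 4, $F_\alpha$ is strictly monotone in each of $x$ and $\xi$. So for $n\in\mathbb Z$ the solution $x_n(\xi)\in[-L,L]$ of $F_\alpha=n$ exists on an interval $J_n\subset[0,1]$, possibly empty. It satisfies $x_n'=-v_\alpha$. Changing variables along these curves gives
$$\sum_n\int_{J_n}h(x_n(\xi))\,d\xi=\frac{1+o(1)}{|D_\alpha|}\int_{-L}^Lh(x)\,\#\{n:x\in x_n(J_n)\}\,dx .$$
For fixed $x$, the range of $\xi\mapsto F_\alpha(x)$ is an interval of length $(1+o(1))\omega_\alpha|D_\alpha|$. This length tends to infinity, so the interval contains $(1+o(1))\omega_\alpha|D_\alpha|$ integers. This proves (13).

Taking $h=1$ gives $\sum_n|J_n|\le C$. The full range of $F_\alpha$ has length $O(|D_\alpha|)$, so at most $C|D_\alpha|$ of the $J_n$ are nonempty.

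Put $G_n(\xi)=F_\beta(x_n(\xi),\xi)$. If $x_n(\xi)$ is counted in (14), then $\operatorname{dist}(G_n(\xi),\mathbb Z)\le C/k$. Now
$$G_n'=(\partial_xF_\beta)(v_\beta-v_\alpha)$$
has constant sign and size comparable to $|D_{\alpha\beta}|$. Hence the set of such $\xi\in J_n$ has measure at most $Ck^{-1}(|J_n|+|D_{\alpha\beta}|^{-1})$. The sum over $n$ is at most $Ck^{-1}(1+|D_\alpha|/|D_{\alpha\beta}|)$. Lemma 4(3) gives (14). ∎

### 4.5. The model levels are Poisson

Let $X^*$ be the multiset union of the $X_\alpha$, over the open channels in case A and over all channels in case B. Put $\rho^*=k^{-1}\sum\omega_\alpha$, summed over the same channels.

**Proposition 6.** *Fix $\varepsilon>0$, a continuous compactly supported $f:\mathbb R\to[0,1]$, and a bounded measurable $h\ge0$. Outside an event of probability at most $Ce^{-c\log^2k}$:*

1. *$|Z_k(X^*,f)-\exp(-\rho^*\int f)|\le\varepsilon$.*
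2. *$|k^{-1}\sum_{x\in X^*}h(x)-\rho^*\int_{-L}^Lh|\le\varepsilon$.*
3. *In case A, at most $\varepsilon k$ closed channels have $X_\alpha\cap[-\delta,\delta]\ne\emptyset$.*

*Proof.* Reveal the $\xi_i$ in order of *decreasing* $i$. The coefficients to the right of all the blocks are revealed at the start. By Lemma 4, the levels of $B_i$ are known once $\xi_i$ is revealed. For functions of these levels, conditional expectation with respect to the past is $\mathbb E_i$.

For the channels making up $X^*$, set
$$Y_\alpha(t)=\sum_{x\in X_\alpha}f(k(x-t)),\qquad p_\alpha=\frac{\omega_\alpha}k\int f .$$
The points of $X_\alpha$ are at least $c$ apart. So for large $k$ at most one summand is nonzero, and $Z_k(X^*,f)=\int_0^1\prod_\alpha(1-Y_\alpha)$.

We check the hypotheses of Lemma 2 with $K\asymp1/\delta$. Both $\int Y_\alpha$ and $p_\alpha$ are $O(1/k)$, so by (8) their sums over a block are $O(\delta)$. By (13), $\mathbb E_iY_\alpha(t)=(1+o(1))p_\alpha$ uniformly in $t$. The total one-point error in a block is therefore $o(\delta)$.

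Only a point of $X_\alpha$ within $C_0/k$ of $X_\beta$ contributes to $\int Y_\alpha Y_\beta$, and it contributes at most $C/k$. Hence (14), (8) and (5) give
$$\sum_{\substack{\alpha,\beta\in B_i\\\alpha\ne\beta}}\mathbb E_i\int_0^1Y_\alpha Y_\beta\le\frac Ck\,\delta k\sum_{1\le n\le C\delta k}\Bigl(\frac1k+\frac\delta n\Bigr)\le C\delta^2\log k=o(\delta).$$
Since $K\asymp\log^2k$, Lemma 2 proves (1).

In (2), each block contributes $O(\delta)$ to $k^{-1}\sum h(x)$. By (13), the conditional means add up to $\rho^*\int_{-L}^Lh+o(1)$. Azuma's inequality gives (2).

For (3), apply the same argument to the closed channels with $h=1_{[-\delta,\delta]}$. The conditional means now add up to $O(\delta)$. ∎

The bounds are uniform in the coefficients on which we conditioned, so they also hold unconditionally.

For each large integer $n$, choose an $n^{-3}$-dense set of $O(n^6)$ points in the admissible parameter set $\{(k,\tau):n\le k\le n+1\}$. Call the union of these sets *the net*. We have $\sum_n n^6e^{-c\log^2n}<\infty$. By the Borel–Cantelli lemma:

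> **(∗)** Almost surely, the conclusions of Proposition 6 hold at all net points with $k$ large enough. This is true simultaneously for any prescribed countable collection of choices of $\gamma,\kappa,L,\varepsilon,f,h$.

The rest of the proof is deterministic.

## 5. Proof of Theorem A

Take $L=3$ and fix a realisation satisfying (∗).

**Step 1: most angular momenta are good.** In this step the implied constants do not depend on $\kappa$. Suppose that $\eta\le1$ and the first inequality in (G1) fails at $s$. Then $s<0$, since $\bar w'\ge2$ on $s\ge0$. If $s\le\frac12\log\kappa$, then $\eta^2=O(\kappa)$.

Cut $[\frac12\log\kappa,0]$ into $O(\kappa^{-1/2}|\log\kappa|)$ intervals of length at most $\sqrt\kappa$. On any one of them containing a point with $|\bar w'|<\kappa$, the oscillation of $\bar w$ is $O(\kappa)$. So $\eta^2$ lies in a union of $O(\kappa^{-1/2}|\log\kappa|)$ intervals of length $O(\kappa)$. The corresponding $\eta$ lie in as many intervals, of total length $O(\kappa^{1/4}|\log\kappa|^{1/2})$.

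Together with (7), this shows that at most $(e(\kappa)+o(1))k$ values $l<k$ are not good, where $e(\kappa)\to0$ as $\kappa\to0$. In particular
$$|\rho^*-1|\le e(\kappa)+o(1).$$

**Step 2: crossing the inner wells.** Let $(k,\tau)$ be a net point. Discard the good $\nu$ having a closed channel as in Proposition 6(3). There are at most $\varepsilon k$ of them. For each remaining $\nu$, all closed channels satisfy
$$\operatorname{dist}(\Phi_\alpha(k),\pi\mathbb Z)>\pi\delta.\tag{15}$$

Let $u$ be the regular solution of (4), so that $u\sim e^{\nu s}$ as $s\to-\infty$. Then $uu'>0$ near $-\infty$. This inequality persists through any interval on which $w<\eta^2$, because there
$$(uu')'=(u')^2+k^2(\eta^2-w)u^2\ge0.$$

It also persists across a closed channel. Suppose that $uu'>0$ at $y-c_0$ but $uu'\le0$ at $z+c_0$. Then (9) with $u_-=u_+=u$ gives $\Phi_\alpha(k)\in\pi\mathbb Z+o(1/k)$, contradicting (15).

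By induction over the channels, $uu'>0$ at the point $y-c_0$ of the open channel. So (10) applies to $u$.

**Step 3: from the angle to the phase.** For $s\ge1$ we have $q=w-\eta^2=e^{2s}-\eta^2$. Extend $\Theta$ continuously to $s\ge1$ by the first formula in (3). In the variable $\sigma=\int_1^s\sqrt q$, the function $v=q^{1/4}u$ solves $v_{\sigma\sigma}+(k^2+P)v=0$, where $P=q^{-3/4}(q^{-1/4})''$. Hence
$$\frac{d\Theta}{d\sigma}=k+\frac P{2k}-\frac P{2k}\cos2\Theta .$$
Both $P$ and $dP/d\sigma$ are bounded and integrable in $\sigma$, uniformly for $\eta\le1$. One integration by parts gives $\int_0^\infty P\cos2\Theta\,d\sigma=O(1/k)$.

The free angle $\Theta^0$ solves the same equation. Thus $\Theta-\Theta^0$ changes by $O(k^{-2})$ between $s=1$ and $s=\infty$. Its limit is $\theta_l/2$ modulo $\pi$, because the phase is characterised by
$$u(\log r)=\mathrm{const}\cdot r^{-1/2}\bigl(\sin(kr-\tfrac{\pi\nu}2+\tfrac\pi4+\tfrac{\theta_l}2)+o(1)\bigr),\qquad r\to\infty.$$
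By (10),
$$\frac{\theta_l}{2\pi}\equiv\frac{\Phi_\alpha(k)}\pi+o(1/k)\pmod1,\tag{16}$$
where $\alpha$ is the open channel of $\nu$.

**Step 4: arbitrary parameters.** Let $(k',\tau')$ be admissible, and let $(k,\tau)$ be a net point within $O(k^{-3})$ of it. Keep the channels of $(k,\tau)$. Passing to $(k',\tau')$ changes the leading terms in Lemma 3 by $O(k^{-2})$, and the values of $R$ by $o(1)$. So (9) and (10), and hence Steps 2 and 3, hold for the equation at $(k',\tau')$ with the same numbers $\Phi_\alpha(k)$.

Let $X$ be the multiset in Theorem A at $(k',\tau')$. By (16), after discarding at most $(e(\kappa)+\varepsilon+o(1))k$ values of $l$, its points agree with those of $X^*$ up to $o(1/k)$ near $[0,1]$. Now (S1), (S2), Step 1 and Proposition 6(1) give
$$\Bigl|Z_{k'}(X,f)-e^{-\int f}\Bigr|\le C_f\,(e(\kappa)+\varepsilon)+o(1),$$
uniformly in $\tau'$, with $C_f$ depending only on $f$.

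Let $\varepsilon$ and $\kappa$ tend to zero along sequences. Countably many $f$ and $\gamma$ suffice. The number of points of $X$ in $[0,1)$ is $\lceil k'\rceil$. This proves Theorem A. ∎

## 6. Proof of Theorem B

Put $X_k=\{\sqrt{\lambda_n}-k\}$ and $\rho=\mathrm{Area}/4\pi=\frac12\int w\,ds$.

We use the classical smoothed Weyl law of Hörmander and Duistermaat–Guillemin [DG, §2]. On a smooth closed surface there is $t_0>0$ such that every Schwartz function $h$ with $\operatorname{supp}\hat h\subset(-t_0,t_0)$ satisfies
$$\sum_\lambda h(\sqrt\lambda-k)=\frac{\mathrm{Area}}{2\pi}\,k\int h+O(1).\tag{17}$$
The sum is over the full Laplace spectrum, with multiplicities.

Fix a Schwartz function $h_1\ge0$ with $\hat h_1$ compactly supported and $h_1\ge1$ on $[-2,2]$. In (∗), include the functions $h_1(x/n)$ for $n\ge1$ and the indicators of intervals with rational endpoints. Fix a realisation satisfying (∗), and let $k\to\infty$ along the net.

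**Step 1: the model levels approximate true levels.** Let $\nu$ be good, so that $\nu\ge1$. Let $N_\nu(\mu)$ be the number of frequencies $\sqrt{\lambda_n}<\mu$ with angular momentum $\nu$. By the min–max principle, it is the number of negative eigenvalues of $-\partial_s^2+\nu^2-\mu^2w$ on $L^2(\mathbb R)$.

For $|\mu-k|\le L+1$, apply Dirichlet–Neumann bracketing at the endpoints of the intervals $[y-c_0,z+c_0]$ of the channels of $\nu$. The complementary intervals contribute nothing, since the potential is positive there by (6).

On the interval of a channel, let $u_-$ and $u_+$ satisfy the left and right boundary conditions respectively. Both the Dirichlet and the Neumann condition give $uu'=0$, so (9) applies. By Sturm's oscillation theorem, the number of negative eigenvalues on this interval is the number of integers $n\ge1$ with $n\pi<\Theta_-+\Theta_+$. Consequently, for some $e_k=o(1/k)$,
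$$\sum_{\alpha:\,\nu_\alpha=\nu}\lfloor F_\alpha(x)-e_k\rfloor\ \le\ N_\nu(k+x)\ \le\sum_{\alpha:\,\nu_\alpha=\nu}\lfloor F_\alpha(x)+e_k\rfloor .$$

Since $\partial_xF_\alpha\ge c$, the counting functions $N_\nu(k+x)$ and $\sum_\alpha\lfloor F_\alpha(x)\rfloor$ reach any given value at points $o(1/k)$ apart. Thus $X^*$ is matched injectively with a sub-multiset $X_k'\subset X_k$, with displacements $o(1/k)$.

**Step 2: the density of the model.** Put
$$\mathcal T(\eta)=\frac1\pi\int_{w>\eta^2}\frac{w\,ds}{\sqrt{w-\eta^2}}.$$
By Fubini's theorem, $\int_0^\infty\mathcal T\,d\eta=\frac12\int w=\rho$.

Let $U_\kappa$ be the open set of $\eta>0$ with $\inf_s(|w-\eta^2|+|w'|)>\kappa$. The function $\mathcal T$ is bounded and continuous on $\overline{U_\kappa}$, and vanishes for large $\eta$. By Sard's theorem, $U_\kappa$ increases to a set of full measure as $\kappa\to0$.

For large $k$, every $\eta\in U_{2\kappa}$ satisfies (G1), and (G1) implies $\eta\in U_{\kappa/2}$. For good $\nu$ we have $\sum_{\nu_\alpha=\nu}\omega_\alpha=\mathcal T(\nu/k)+o(1)$. Using (7), and applying Fatou's lemma in both directions to the Riemann sums, we get
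$$\int_{U_{2\kappa}}\mathcal T\ \le\ \liminf_{k\to\infty}\rho^*\ \le\ \limsup_{k\to\infty}\rho^*\ \le\ \rho .\tag{18}$$
The left side tends to $\rho$ as $\kappa\to0$.

**Step 3: few levels are unmatched.** Take $h(x)=h_1(x/n)$, with $n$ so large that (17) applies. Every level in $X_k'$ has $\nu\ge1$, and so occurs twice in the full spectrum. Also $h\ge0$, and $h\ge1$ on $[-2,2]$. Therefore (17) and Proposition 6(2) give
$$\#\bigl((X_k\setminus X_k')\cap[-2,2]\bigr)\le\sum_\lambda h(\sqrt\lambda-k)-2\sum_{x\in X_k'}h(x)=2k\Bigl(\rho\int_{\mathbb R}h-\rho^*\int_{-L}^Lh\Bigr)+o(k).$$
By (18), this is an arbitrarily small multiple of $k$ when $\kappa$ is small and $L$ is large.

**Step 4: conclusion.** Combine Steps 1–3 with (S1), (S2) and Proposition 6(1), and then let $\kappa\to0$ and $L\to\infty$. This gives $Z_k(X_k,f)\to\exp(-\rho\int f)$ along the net.

In the same way, Proposition 6(2) gives $\#(X_k\cap I)\sim\rho k|I|$ for every interval $I\subset(-2,2)$ of positive length. Here we compare $I$ with slightly smaller and larger intervals having rational endpoints.

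Passing from a net point to an arbitrary $k$ shifts all points by $O(k^{-3})$. So both limits hold through the reals, and $X_k$ is asymptotically Poisson with density $\rho$.

Finally, consecutive frequencies in $[k,k+1)$ satisfy
$$\frac{\mathrm{Area}}{8\pi}(\lambda_{n+1}-\lambda_n)=(1+O(1/k))\,\rho k\bigl(\sqrt{\lambda_{n+1}}-\sqrt{\lambda_n}\bigr).$$
Apply Lemma 1 and sum over integer $k$. At most one gap is lost per window. This proves (2). ∎
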